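\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\newcommand\Q{\mathbb{Q}}
\newcommand\Z{\mathbb{Z}}
\newcommand\F{\mathbb{F}}
\newcommand\A{\mathbb{A}}
\renewcommand\P{\mathbb{P}}
\newcommand\Fbar{\overline{\mathbb{F}}}
\newcommand\Xbar{\overline{X}}
\newcommand\kbar{\overline{k}}
\newcommand\cV{\mathcal{V}}

\begin{document}
\frenchspacing

\begin{center}
{\bf\large A quartic K3 surface over $\F_2(t)$ with Picard number one\\
and infinitely many rational curves over the ground field}
\end{center}
\begin{center}
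Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}\small
\begin{minipage}{4.4in}
We give an explicit smooth quartic surface over $\F_2(t)$ that has geometric
Picard number $1$ and no nontrivial automorphisms, and yet contains infinitely
many rational curves parametrized over $\F_2(t)$. Its rational points are
Zariski dense, and on every nonempty open subset their number grows at least
like a power of the height. All computations can be checked by hand.
\end{minipage}
\end{center}

\section{Introduction}

Throughout, $\kbar$ is an algebraic closure of a field $k$, and $\Xbar$ is the
base change to $\kbar$ of a variety $X$ over $k$. The Picard number of a K3
surface $X$ always means the rank of $\Pic\Xbar$. We call a curve on $X$
{\em parametrized over $k$} if it is the image of a nonconstant $k$-morphism
$\P^1_k\to X$. The basic result on the density of rational points on K3
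surfaces is due to Bogomolov and Tschinkel, see [BT].

\begin{theorem}\label{BT}
Let $X$ be a K3 surface over a number field $K$. If $\Xbar$ has an elliptic
fibration or $\Aut\Xbar$ is infinite, then $X(L)$ is Zariski dense for some
finite extension $L$ of $K$.
\end{theorem}

Van Luijk tested these hypotheses on two quartic surfaces over $\Q$ with
$\Aut\Xbar=\{1\}$, see [VL1], Thm.~1.6 and 1.7. The first has a dense set of
rational points, obtained from an elliptic fibration. The second has no such
fibration, and the infinitely many points found on it lie on one conic. In
[VL2] he constructed quartics over $\Q$ with Picard number $1$ and infinitely
many rational points, again on a single curve. He asked there (Question~2)
whether the rational points can be potentially dense on a K3 surface with
Picard number $1$ over a number field. Such a surface satisfies neither
hypothesis of Theorem \ref{BT}.

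Hassett and Tschinkel [HT] answered the analogous question over function
fields of complex curves. They use very general pencils, and so rely on the
field of constants being uncountable. We have found no example in the
literature over any global field; see the introduction of [Go] for a recent
account of the problem. Our main result gives one over $\F_2(t)$, with a
property that is much stronger than density.

\begin{theorem}\label{main}
Let $k$ be a field of characteristic $2$, take $t\in k$, and let
$X\subset\P^3_k(x,y,z,w)$ be given by
\begin{equation}\label{quartic}
x^3y+y^3z+z^3w+w^4+xzw^2+tz^4=0.
\end{equation}
\begin{itemize}
\item[{\rm (1)}] The surface $X$ is smooth and contains infinitely many curves
that are parametrized over $k$.
\item[{\rm (2)}] If $t$ is transcendental over $\F_2$, then $\Pic\Xbar$ is
generated by the hyperplane class, we have $\Aut\Xbar=\{1\}$, and $X(k)$ is
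Zariski dense in $X$.
\end{itemize}
\end{theorem}

In the situation of (2) no nonzero divisor class has square $0$, so $\Xbar$
has no elliptic fibration. Over algebraically closed fields, K3 surfaces are
known in great generality to contain infinitely many rational curves, see [LL]
and [CGL]. Those results do not control the fields over which the curves are
defined. In Theorem \ref{main} they are all defined over the ground field.

This has a consequence for counting points. The usual heuristic for a quartic
form in four variables predicts about $\log B$ solutions of height at most
$B$. For Picard number $1$ over number fields, Van Luijk has suggested that
this is correct once finitely many curves are removed. The analogue over
$\F_2(t)$ is false. Here the height of a point with coprime coordinates in
$\F_2[t]$ is $2^d$, where $d$ is the largest degree of a coordinate.

\begin{corollary}\label{growth}
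Let $X$ be the surface (\ref{quartic}) over $\F_2(t)$. For every nonempty open
subset $U\subset X$ there is a $\delta>0$ such that for all large $B$ the set
$U(\F_2(t))$ contains at least $B^\delta$ points of height at most $B$.
\end{corollary}

The construction also shows that in characteristic $2$ a K3 surface with
Picard number $1$ can be dominated by a product of curves.

\begin{theorem}\label{product}
Let $X$ be as in Theorem \ref{main} and let $E_0$ be the elliptic curve
$\eta^2+\eta=\xi^3$ over $\kbar$. Then there are a curve $C$ over $\kbar$ and
a dominant rational map $E_0\times C\dashrightarrow\Xbar$.
\end{theorem}

The surface in Theorem \ref{main}(2) is not isotrivial, see Remark
\ref{noniso}. This matters, because for surfaces that come from a finite field
the Frobenius map supplies extra points. Indeed, a short argument settles that
case completely, in every characteristic.

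\begin{theorem}\label{constant}
For every K3 surface $X$ over a finite field $\F_q$ there is a finite
extension $K$ of $\F_q(t)$ such that $X(K)$ is Zariski dense in $X\times K$.
\end{theorem}

Section \ref{idea} explains the strategy for Theorem \ref{main} and contains
three general lemmas. In section \ref{curves} we construct the curves. Section
\ref{picard} contains the computations that determine the Picard group and the
automorphisms. The results above are proved in section \ref{proofs}. Our
construction depends on characteristic $2$ in an essential way, and we make no
claim about number fields.

\section{The idea}\label{idea}

As in [BT] and [VL1], the points will be multiples of a point of infinite
order on an elliptic curve over a rational function field $k(\tau)$. This
curve need not be the generic fiber of a fibration of $X$. It is enough that
it maps to $X$ and moves with $\tau$. Ours will be the normalization of a
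singular plane section.

\begin{lemma}\label{plane}
Let $X\subset\P^3_k$ be a surface and let $\Pi$ be a plane over $k(\tau)$ that
contains no point of $X(\kbar)$. If $X\cap\Pi$ has infinitely many points over
$k(\tau)$, then $X$ contains infinitely many curves parametrized over $k$.
\end{lemma}
\begin{proof}
A point $P$ of $X\cap\Pi$ over $k(\tau)$ defines a morphism $\P^1_k\to X$. It
is nonconstant, as $\Pi$ contains no point of $X(k)$. Its image $Z$ is a
geometrically irreducible curve with $P\in Z(k(\tau))$. The points of
$Z(\kbar)$ do not lie on $\Pi$, so $Z\times k(\tau)$ meets $\Pi$ in a finite
set. Hence each curve $Z$ arises from only finitely many points $P$.
\end{proof}

The Picard number is bounded in two steps. The first shows that in a suitable
family either all or none of the primitive cohomology is algebraic. It is an
instance of the method of detecting irreducible monodromy by a second moment,
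which was developed by Katz, see [Ka].

\begin{lemma}\label{moment}
Let $\pi\colon\mathcal{X}\to\A^1_{\F_2}$ be a family of smooth quartic
surfaces in $\P^3$. For $q=2^n$ and $a\in\F_q$ set
$S_q(a)=\#\mathcal{X}_a(\F_q)-q^2-q-1$. Suppose that
$$
\lim_{n\to\infty}\ q^{-3}\sum_{a\in\F_q}S_q(a)^2=1.
$$
Then the generic fiber of $\pi$ has Picard number $1$ or $22$.
\end{lemma}
\begin{proof}
Fix an odd prime $l$ and let $\cV\subset R^2\pi_*\Q_l(1)$ be the orthogonal
complement of the hyperplane class. This sheaf is lisse of rank $21$, pure of
weight $0$, and self-dual under the cup product. The trace of Frobenius on its
stalk at $a\in\F_q$ is $S_q(a)/q$. Let $V$ be the geometric generic stalk,
with its action of $G=\pi_1(\A^1_{\Fbar_2})$. Set
$H^i=H^i_c(\A^1_{\Fbar_2},\cV\otimes\cV)$ and let $\Phi$ be the geometric
Frobenius of $\F_2$. We have $H^0=0$, so the trace formula reads
$$
q^{-2}\sum_{a\in\F_q}S_q(a)^2=\Tr(\Phi^n\mid H^2)-\Tr(\Phi^n\mid H^1).
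$$
The last term is $O(\sqrt q)$ by [De1], Thm.~3.3.1. The space $H^2$ is the
twisted space of coinvariants $(V\otimes V)_G(-1)$. Its dimension is
$d=\dim\End_G V$, and the eigenvalues of $\Phi$ on it are
$2\alpha_1,\ldots,2\alpha_d$, with all $\alpha_i$ of complex absolute value
$1$. The hypothesis thus says that $\sum_i\alpha_i^n$ tends to $1$. Along a
suitable sequence of integers $n$ all the $\alpha_i^n$ tend to $1$, so we have
$d=1$.

Let $\rho$ be the Picard number of the generic fiber. Let $N\subset V$ be
spanned by those divisor classes on the geometric generic fiber that are
orthogonal to the hyperplane class. This subspace is stable under $G$. By the
Hodge index theorem it is nondegenerate of dimension $\rho-1$. The orthogonal
projection onto $N$ therefore lies in $\End_GV$. It is a scalar, so we have
$N=0$ or $N=V$.
\end{proof}

The second step excludes Picard number $22$. It uses Stienstra's description
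of the formal Brauer group.

\begin{lemma}\label{brauer}
Let $F\in\Z[x,y,z,w]$ be a quartic form whose reduction modulo $2$ defines a
smooth surface $Y$. Let $B_n$ be the coefficient of $(xyzw)^{n-1}$ in
$F^{n-1}$. If $Y$ has Picard number $22$, then we have $B_n/n\in\Z_2$ for all
$n\geq1$.
\end{lemma}
\begin{proof}
By [St], Thm.~1, the formal Brauer group of $Y$ is the reduction of the
one-dimensional formal group law over $\Z_2$ with logarithm
$\ell(T)=\sum_{n\geq1}B_nT^n/n$. A K3 surface whose formal Brauer group has
finite height $h$ has Picard number at most $22-2h$, see [Ar], Thm.~0.1, and
[AM]. In our case the height is therefore infinite. This means that
multiplication by $2$ is given by $2g(T)$ for some $g\in T\Z_2[[T]]$. We find
$$
\ell(T)=\tfrac12\,\ell(2g(T))=\sum_{n\geq1}\frac{2^{n-1}}{n}B_n\,g(T)^n,
$$
which lies in $\Z_2[[T]]$, because $2^{n-1}/n$ lies in $\Z_2$ for every $n$.
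\end{proof}

\section{An explicit plane section of genus one}\label{curves}

In this section and the next, $k$ has characteristic $2$. For $t\in k$ we
write $F_t$ for the left-hand side of (\ref{quartic}) and $X_t$ for the
surface it defines. The partial derivatives of $F_t$ with respect to
$x,y,z,w$ are
\begin{equation}\label{partials}
x^2y+zw^2,\qquad x^3+y^2z,\qquad y^3+z^2w+xw^2,\qquad z^3.
\end{equation}
Their only common zero is $[0:0:0:1]$. This point is not on $X_t$, so $X_t$ is
smooth for every $t$.

Let $\tau$ be a variable over $k$ and set
$$
m=\tau^2+\tau^{-8},\qquad \beta=\tau^{-4}m=\tau^{-2}+\tau^{-12},
$$
$$
h(u)=\tau^4u^2+m^3+\tau^3,\qquad f(u)=u^4+mu^2+u+t.
$$
Let $\Pi$ be the plane $x=\tau^4y+mz$. It is the tangent plane to $X_t$ at
$[\tau^4:1:0:\tau^3]$. Let $E$ be the curve over $k(\tau)$ given by
\begin{equation}\label{E}
v^2+h(u)v=\beta f(u),
\end{equation}
completed in the weighted projective plane in which $u$ has weight $1$ and $v$
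has weight $2$.

\begin{proposition}\label{elliptic}
For every $t\in k$ the following statements hold.
\begin{itemize}
\item[{\rm (a)}] The map
$(u,v)\mapsto[\tau^4v+m\beta:v:\beta:\tau^3v+\beta u]$ sends the affine part
of $E$ injectively to $X_t\cap\Pi$.
\item[{\rm (b)}] The curve $E$ is smooth and has two points $P_0,P_1$ at
infinity, both defined over $k(\tau)$.
\item[{\rm (c)}] Over an algebraic closure $\Omega$ of $\kbar(\tau)$, the
curve $E$ is isomorphic to $E_0\colon\eta^2+\eta=\xi^3$.
\item[{\rm (d)}] On the elliptic curve $E$ with origin $P_0$, the point $P_1$
has infinite order.
\end{itemize}
\end{proposition}
\begin{proof}
Substitute $x=\tau^4+mz$, $y=1$, and $w=\tau^3+uz$ in $F_t$. We have $y^3z=z$
and
\begin{align*}
x^3y&=\tau^{12}+\tau^8mz+\tau^4m^2z^2+m^3z^3, &
z^3w&=\tau^3z^3+uz^4,\\
xzw^2&=\tau^{10}z+\tau^6mz^2+\tau^4u^2z^3+mu^2z^4, &
w^4&=\tau^{12}+u^4z^4.
\end{align*}
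The constant terms cancel. The coefficient of $z$ in $F_t$ is
$\tau^8m+\tau^{10}+1=0$, and that of $z^2$ is $\tau^4m(m+\tau^2)=\beta$. This
gives
\begin{equation}\label{identity}
F_t(\tau^4+mz,\,1,\,z,\,\tau^3+uz)=z^2\bigl(\beta+h(u)z+f(u)z^2\bigr).
\end{equation}
Setting $z=\beta/v$ and multiplying by $v^4$, we see that the value of $F_t$
at the point in (a) is $\beta^3(v^2+h(u)v+\beta f(u))$. The map is injective
because $\beta$ is nonzero. This proves (a).

We have $h'=0$ and $f'=1$. The derivative of $v^2+hv+\beta f$ with respect to
$u$ is therefore $\beta\neq0$, so the affine part of $E$ is smooth. At
infinity the function $\zeta=v/u^2$ satisfies $\zeta^2+\tau^4\zeta=\beta$.
This equation has the two simple roots $\tau^{-6}$ and $\tau^{-6}+\tau^4$,
which proves (b).

For (c), choose $r,\alpha\in\Omega$ with $h(r)=0$ and
$\alpha^3=\tau^{-8}\beta$. Set $s=1/(u+r)$ and $\theta=v/h(u)$. We have
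$h(u)=\tau^4s^{-2}$ and $f(u)=f(r)+s^{-1}+ms^{-2}+s^{-4}$, so (\ref{E}) becomes
$$
\theta^2+\theta=\alpha^3\bigl(f(r)s^4+s^3+ms^2+1\bigr).
$$
Now choose $c,p_0\in\Omega$ with
\begin{equation}\label{ceq}
\alpha(c^8+c^2)=f(r)+\alpha^3m^2
\end{equation}
and $p_0^2+p_0=\alpha^3+c^3$. Set
$p=(\alpha^3m+\alpha^2c+\alpha^2c^4)s^2+\alpha c^2s+p_0$. From (\ref{ceq}) we
get
$$
p^2+p=\alpha^3f(r)s^4+(\alpha^3m+\alpha^2c)s^2+\alpha c^2s+\alpha^3+c^3.
$$
Hence $\xi=\alpha s+c$ and $\eta=\theta+p$ satisfy $\eta^2+\eta=\xi^3$. These
changes of variables are birational, so they give an isomorphism of smooth
projective curves $E\times\Omega\to E_0\times\Omega$.

The function $s$ vanishes at $P_0$ and $P_1$. These points are therefore sent
to the two points $Q$ and $-Q$ of $E_0$ with $\xi=c$. Suppose that (d) fails.
Then $2Q$ is a torsion point, and so is $Q$. All torsion points of $E_0$ are
defined over $\Fbar_2$, so we have $c\in\kbar$. Note that
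$$
r^2=\tau^{-4}m^3+\tau^{-1}
$$
lies in $\kbar(\tau)$. It is not a square there, as $m$ is a square and $\tau$
is not. Thus $r$ has degree $2$ over $\kbar(\tau)$. On the other hand,
(\ref{ceq}) can be written as
$$
r=\alpha(c^8+c^2)+\alpha^3m^2+r^4+mr^2+t.
$$
This places $r$ in the field $\kbar(\tau,\alpha)$, which has degree $1$ or $3$
over $\kbar(\tau)$. The contradiction proves (d).
\end{proof}

\begin{remark}
Here is how equation (\ref{quartic}) was chosen. The plane $z=0$ cuts out the
rational curve $x^3y=w^4$. In characteristic $2$ every tangent line to this
curve has contact of order $4$. If moreover $\partial F/\partial w$ is
divisible by $z^2$, then the tangent plane to the quartic $F=0$ at a general
point of the curve cuts out a tacnode or worse. That section has geometric
genus at most $1$. The term $xzw^2$ makes the two branches of the tacnode
distinct and rational over $k(\tau)$; they are $P_0$ and $P_1$. Using the
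branches of a singular plane section as points on an elliptic curve goes back
to [VL2], section 3, where the plane is fixed. The new feature is that the
plane and both branches move in a rational family.
\end{remark}

\section{The Picard number and the automorphisms}\label{picard}

\begin{proposition}\label{picone}
If $t$ is transcendental over $\F_2$, then $X_t$ has Picard number $1$.
\end{proposition}

The proof consists of two computations, which provide the input for Lemmas
\ref{moment} and \ref{brauer}.

\begin{lemma}\label{count}
For $q=2^n$ and $a\in\F_q$ set $S_q(a)=\#X_a(\F_q)-q^2-q-1$. Then we have
$$
\Bigl|\,\sum_{a\in\F_q}S_q(a)^2-q^2(q-1)\Bigr|\leq18\,q^{5/2}.
$$
\end{lemma}
\begin{proof}
Set $\psi(b)=(-1)^{\Tr b}$, with the trace taken from $\F_q$ to $\F_2$. We
will repeatedly use $\psi(b^2)=\psi(b)$. The curve $x^3y=w^4$ in the plane
$z=0$ has $q+1$ points. The number of points of $X_a$ with $z=1$ is
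$$
\frac1q\sum_{\lambda,x,y\in\F_q}\psi\bigl(\lambda(x^3y+y^3+a)\bigr)
\sum_{w\in\F_q}\psi\bigl((\lambda+\lambda^2x^2+\lambda^4)w^4\bigr).
$$
The inner sum equals $q$ if $\lambda+\lambda^2x^2+\lambda^4=0$ and vanishes
otherwise. The terms with $\lambda=0$ contribute $q^2$. For
$\lambda=\mu^2\neq0$ the condition says that $x$ equals
$x_\mu=\mu^2+\mu^{-1}$. We obtain
$$
S_q(a)=\sum_{\mu\in\F_q^*}\psi(a\mu^2)T(\mu)
\qquad\text{with}\qquad
T(\mu)=\sum_{y\in\F_q}\psi\bigl(\mu^2(y^3+x_\mu^3y)\bigr).
$$
Orthogonality of characters gives $\sum_aS_q(a)^2=q\sum_\mu T(\mu)^2$. Writing
the two variables in $T(\mu)^2$ as $y$ and $y+e$, we get
$$
T(\mu)^2=\sum_{e\in\F_q}\psi\bigl(\mu^2(e^3+x_\mu^3e)\bigr)
\sum_{y\in\F_q}\psi\bigl((\mu^2e+\mu^4e^4)y^2\bigr).
$$
Here the inner sum equals $q$ if $e=0$ or $\mu^2e^3=1$, and vanishes
otherwise. The map $r\mapsto(r^3,r^{-2})$ is a bijection from $\F_q^*$ to the
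set of pairs $(\mu,e)$ with $\mu^2e^3=1$. For such a pair we have
$$
\mu^2ex_\mu^3=r^4(r^6+r^{-3})^3=r^{22}+r^{13}+r^4+r^{-5}.
$$
Inside $\psi$ we may replace $r^{22}$ by $r^{11}$ and $r^4$ by $r$, so we
conclude
$$
\sum_{a\in\F_q}S_q(a)^2=q^2(q-1)+
q^2\sum_{r\in\F_q^*}\psi(r^{13}+r^{11}+r+1+r^{-5}).
$$
The function in the last sum has two poles, of odd orders $13$ and $5$. By
Weil's bound that sum has absolute value at most $(13+5)\sqrt q$.
\end{proof}

\begin{lemma}\label{coefficient}
Set $F=x^3y+y^3z+z^3w+w^4+xzw^2+z^4\in\Z[x,y,z,w]$. The coefficient $B_{64}$
of $(xyzw)^{63}$ in $F^{63}$ is congruent to $32$ modulo $64$.
\end{lemma}
\begin{proof}
We have $B_{64}=\sum 63!/(n_1!\cdots n_6!)$, where $n_1,\ldots,n_6\geq0$ are
the exponents of the six monomials of $F$, in the order given. They are
subject to
$$
3n_1+n_5=n_1+3n_2=n_2+3n_3+n_5+4n_6=n_3+4n_4+2n_5=63.
$$
The first two equations give $n_1=63-3n_2$ and $n_5=9(n_2-14)$. From
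$0\leq2n_5\leq63$ we find $14\leq n_2\leq17$. For each $n_2$, the last two
equations bound $n_3$, fix it modulo $4$, and determine $n_4$ and $n_6$ in
terms of it. This yields the twelve solutions in the columns below. The last
row gives the total number $\sigma$ of ones in the binary expansions of
$n_1,\ldots,n_6$.
$$
\begin{array}{c|cccc|cccc|cc|cc}
n_1&21&21&21&21&18&18&18&18&15&15&12&12\\
n_2&14&14&14&14&15&15&15&15&16&16&17&17\\
n_3&3&7&11&15&1&5&9&13&3&7&1&5\\
n_4&15&14&13&12&11&10&9&8&6&5&2&1\\
n_5&0&0&0&0&9&9&9&9&18&18&27&27\\
n_6&10&7&4&1&9&6&3&0&5&2&4&1\\
\hline
\sigma&14&15&13&13&14&14&14&12&13&13&11&12
\end{array}
$$
By Legendre's formula the corresponding multinomial coefficient has $2$-adic
valuation $\sigma-6$. One term therefore has valuation $5$, while all the
others are divisible by $64$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{picone}]
The Picard number does not change under extension of the ground field, so we
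may assume $k=\F_2(t)$. Then $X_t$ is the generic fiber of the smooth family
over $\A^1_{\F_2}$ given by (\ref{quartic}). By Lemmas \ref{moment} and
\ref{count} its Picard number is $1$ or $22$. By Lemmas \ref{brauer} and
\ref{coefficient} the fiber $X_1$ over $\F_2$ has Picard number less than
$22$. As the Picard number cannot drop under smooth specialization (see [Fu],
Example 20.3.6), that of $X_t$ is $1$.
\end{proof}

The next lemma deals with linear automorphisms and with linear isomorphisms
between members of the family at the same time.

\begin{lemma}\label{linear}
Suppose that $k$ is algebraically closed and take $t,t'\in k$. If an
automorphism of $\P^3_k$ maps $X_t$ onto $X_{t'}$, then it is the identity and
we have $t=t'$.
\end{lemma}
\begin{proof}
After scaling, the automorphism is given by linear forms $x',y',z',w'$ with
\begin{equation}\label{same}
F_{t'}(x',y',z',w')=F_t(x,y,z,w).
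\end{equation}
By the chain rule, $z'^3$ is a linear combination of the cubics
(\ref{partials}). None of these contains $w^3$, so $z'$ does not involve $w$.
Then $z'^3$ is a combination of $x^3+y^2z$ and $z^3$ alone. It has no term
$y^3$, so $z'$ does not involve $y$. The coefficient of $x^3+y^2z$ is
therefore zero, and we have $z'=cz$ for some $c\in k^*$.

The automorphism fixes $[0:0:0:1]$, the only common zero of (\ref{partials}).
It also fixes $[0:1:0:0]$, the only singular point of the curve
$z=x^3y+w^4=0$. Hence $x'$ is a linear form in $x$ and $z$, and we have
$$
y'=by+L,\qquad w'=dw+M,
$$
with $b,d\in k^*$ and linear forms $L,M$ in $x$ and $z$. The terms of
(\ref{same}) that involve $w$ give
$$
d^4w^4+cd^2x'zw^2+c^3dz^3w=w^4+xzw^2+z^3w,
$$
so we have $d=1$, $c^3=1$, and $cx'=x$. The terms that involve $y$ then give
$$
bx^3y+cz(b^3y^3+b^2y^2L+byL^2)=x^3y+y^3z,
$$
so we have $L=0$ and $b=c=1$. What remains of (\ref{same}) is
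$M^4+xzM^2+z^3M=(t+t')z^4$. The coefficient of $x^4$ shows that $M$ is a
multiple of $z$. The coefficient of $xz^3$ then shows $M=0$, and $t=t'$
follows.
\end{proof}

\section{Proof of the main theorems}\label{proofs}

\begin{proof}[Proof of Theorem \ref{main}]
We saw at the start of section \ref{curves} that $X$ is smooth. The elements
$1,\tau^4,m$ are linearly independent over $\kbar$. The only point of
$\P^3(\kbar)$ on $\Pi$ is therefore $[0:0:0:1]$, which is not on $X$. By
Proposition \ref{elliptic} the intersection $X\cap\Pi$ has infinitely many
points over $k(\tau)$. Part (1) now follows from Lemma \ref{plane}.

Suppose that $t$ is transcendental. Then $k$ is infinite, so each curve
parametrized over $k$ lies in the Zariski closure of $X(k)$. This closure
contains infinitely many curves, so it is all of $X$. By Proposition
\ref{picone} the lattice $\Pic\Xbar$ has rank $1$. It is even and the
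hyperplane class $H$ satisfies $H^2=4$, so $H$ is a generator. Every
automorphism of $\Xbar$ fixes the ample generator $H$ and is therefore linear,
cf.~[VL1], Prop.~2.3. Lemma \ref{linear} yields $\Aut\Xbar=\{1\}$.
\end{proof}

\begin{remark}\label{noniso}
The same argument shows that for distinct transcendental $t,t'\in k$ the
surfaces $X_t$ and $X_{t'}$ are not isomorphic over $\kbar$. We thus get
infinitely many different examples over each field of characteristic $2$ that
is not algebraic over $\F_2$. None of them is isomorphic over $\kbar$ to a
surface defined over $\Fbar_2$. Otherwise, an automorphism of $\kbar$ over
$\Fbar_2$ that sends $t$ to $t+1$ would show that $X_t$ and $X_{t+1}$ are
isomorphic over $\kbar$.
\end{remark}

\begin{proof}[Proof of Corollary \ref{growth}]
The complement of $U$ contains only finitely many curves. By Theorem
\ref{main} there is a nonconstant morphism $\varphi\colon\P^1\to X$ over
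$\F_2(t)$ whose image meets $U$. Suppose it is given by forms of degree $d$.
Then $\varphi$ is at most $d$-to-one and sends all but finitely many points
into $U$. It sends points of height at most $A$ to points of height $O(A^d)$.
The number of points of height at most $A$ in $\P^1(\F_2(t))$ is bounded below
by a positive multiple of $A^2$, so any positive $\delta<2/d$ will do.
\end{proof}

\begin{proof}[Proof of Theorem \ref{product}]
The isomorphism in Proposition \ref{elliptic}(c) is defined over a finite
extension of $\kbar(\tau)$, which is the function field of a curve $C$.
Together with the map in part (a) it gives a rational map
$E_0\times C\dashrightarrow\Xbar$, which sends the generic fiber over $C$ to a
curve in $\Pi$. If the map were not dominant, then the closure of its image
would be an irreducible curve over $\kbar$ whose base change lies in $\Pi$.
This is impossible, as $\Pi$ contains no point of $X(\kbar)$.
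\end{proof}

\begin{proof}[Proof of Theorem \ref{constant}]
Let $\Omega$ be an algebraic closure of $\F_q(t)$. We first find an
irreducible curve $\Gamma\subset X\times\Omega$ of geometric genus at most $1$
that is not defined over $\Fbar_q$. By [De2], the surface $\Xbar$ lifts with
an ample line bundle to a complete discrete valuation ring of characteristic
$0$. By the theorem of Bogomolov and Mumford (see the appendix of [MM], or
[Hu], Ch.~13), the geometric generic fiber is covered by curves of geometric
genus at most $1$ and bounded degree. Every point of $X(\Fbar_q)$ lifts, and
the components of the reduction of such a curve again have geometric genus at
most $1$ and bounded degree. So $\Xbar$ contains infinitely many such curves.

Morphisms of bounded degree from smooth curves of genus at most $1$ to $\Xbar$
fit into finitely many families over irreducible varieties. One of these
families has two members whose images are different curves. Join them by an
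irreducible curve in the base, embed its function field in $\Omega$, and let
$\Gamma$ be the image of the generic member. If $\Gamma$ were defined over
$\Fbar_q$, then both members would map onto it, so $\Gamma$ is as required.

Every elliptic curve over $\Omega$ has a point of infinite order, see [FJ],
Thm.~10.1. Hence there is a finite extension $K$ of $\F_q(t)$ such that
$\Gamma$ contains infinitely many points of $X(K)$. Let $Z$ be the Zariski
closure of $X(K)$ in $X\times\Omega$, so that $\Gamma\subset Z$. The
automorphism $\phi\colon a\mapsto a^q$ of $\Omega$ acts on $X\times\Omega$. It
maps $X(K)$ into itself, so $Z$ contains $\phi^n(\Gamma)$ for all $n\geq0$.
These curves are distinct, because a curve fixed by $\phi^n$ with $n\geq1$ is
defined over $\F_{q^n}$. We conclude $Z=X\times\Omega$.
\end{proof}

\section*{References}

\begin{itemize}
\item[{[Ar]}] Artin, M., Supersingular K3 surfaces, {\em Ann. Sci. \'Ecole
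Norm. Sup.}, {\bf 7} (1974), pp. 543--567.
\item[{[AM]}] Artin, M. and Mazur, B., Formal groups arising from algebraic
varieties, {\em Ann. Sci. \'Ecole Norm. Sup.}, {\bf 10} (1977), pp. 87--131.
\item[{[BT]}] Bogomolov, F. and Tschinkel, Yu., Density of rational points on
elliptic K3 surfaces, {\em Asian J. Math.}, {\bf 4} (2000), pp. 351--368.
\item[{[CGL]}] Chen, X., Gounelas, F., and Liedtke, C., Curves on K3 surfaces,
{\em Duke Math. J.}, {\bf 171} (2022), pp. 3283--3362.
\item[{[De1]}] Deligne, P., La conjecture de Weil II, {\em Publ. Math.
IH\'ES}, {\bf 52} (1980), pp. 137--252.
\item[{[De2]}] Deligne, P., Rel\`evement des surfaces K3 en caract\'eristique
nulle, {\em Surfaces alg\'ebriques}, Lecture Notes in Math. {\bf 868} (1981),
pp. 58--79.
\item[{[FJ]}] Frey, G. and Jarden, M., Approximation theory and the rank of
abelian varieties over large algebraic fields, {\em Proc. London Math. Soc.},
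{\bf 28} (1974), pp. 112--128.
\item[{[Fu]}] Fulton, W., {\em Intersection Theory}, second edition, Springer,
1998.
\item[{[Go]}] Gong, T., On potential density of rational points on
hyperk\"ahler varieties, {\em preprint}, {\tt arXiv:2611.00311}, 2026.
\item[{[HT]}] Hassett, B. and Tschinkel, Yu., Potential density of rational
points for K3 surfaces over function fields, {\em Amer. J. Math.}, {\bf 130}
(2008), pp. 1263--1278.
\item[{[Hu]}] Huybrechts, D., {\em Lectures on K3 Surfaces}, Cambridge
University Press, 2016.
\item[{[Ka]}] Katz, N., {\em Moments, Monodromy, and Perversity: a Diophantine
Perspective}, Ann. of Math. Studies {\bf 159}, Princeton University Press,
2005.
\item[{[LL]}] Li, J. and Liedtke, C., Rational curves on K3 surfaces,
{\em Invent. Math.}, {\bf 188} (2012), pp. 713--727.
\item[{[MM]}] Mori, S. and Mukai, S., The uniruledness of the moduli space of
curves of genus $11$, {\em Algebraic Geometry (Tokyo/Kyoto, 1982)}, Lecture
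Notes in Math. {\bf 1016} (1983), pp. 334--353.
\item[{[St]}] Stienstra, J., Formal group laws arising from algebraic
varieties, {\em Amer. J. Math.}, {\bf 109} (1987), pp. 907--925.
\item[{[VL1]}] Van Luijk, R., Quartic K3 surfaces without nontrivial
automorphisms, {\tt arXiv:math/0511542}, 2005.
\item[{[VL2]}] Van Luijk, R., K3 surfaces with Picard number one and
infinitely many rational points, {\em Algebra Number Theory}, {\bf 1} (2007),
pp. 1--15.
\end{itemize}

\end{document}
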